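\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\BG}{{\sf G}}
\newcommand{\Es}{{\rm Es}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\hf}{{\textstyle\frac12}}
\newcommand{\thf}{{\textstyle\frac32}}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large Exact Growth Constants for\\ Loop-Erased Random Walk in Two Dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the infinite loop-erased random walk on $\Z^2$ visits a distant point $x$ with probability asymptotic to $2^{-23/8}\pi^2e^{9\zeta'(-1)}|x|^{-3/4}$. We also find the one-point function, with its constant, for the walk from an interior point to the boundary of any simply connected domain. This gives the exact coefficient of $n^{5/4}$ in the expected length of the walk in a disk of radius $n$. The proof rests on a determinant formula involving the square of the Hilbert matrix.
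\end{abstract}

\section{Introduction}

Let $S$ be simple random walk in $\Z^2\subset\C$, let $\sigma_A$ be its exit time from $A$, and let $L$ denote chronological loop erasure. Put
\[ C_n=\{x\in\Z^2:|x|<n\},\qquad p_A(v,x)=\Prob^v\{x\in L(S[0,\sigma_A])\},\qquad p_A(x)=p_A(0,x). \]
As $m\to\infty$, the paths $L(S[0,\sigma_{C_m}])$ started at $0$ converge in law to the infinite loop-erased random walk (LERW) $\hat S$. Three natural measures of growth are the exit time $\hat\sigma_n$ of $\hat S$ from $C_n$, the number of points of $\hat S$ in $C_n$, and the number $M_n$ of steps of $L(S[0,\sigma_{C_n}])$.

Lawler \cite{L99} proved that $\E[\hat\sigma_n]\ge cn^{1+\epsilon}$. Kenyon \cite{K00} showed that the growth exponent is $5/4$, and Masson \cite{Mas} extended this to other lattices. By \cite{L14,BM}, both $\E[\hat\sigma_n]$ and $\E[M_n]$ are comparable to $n^{5/4}$. Bene\v s, Lawler and Viklund \cite{BLV} found the asymptotic one-point function of LERW between two boundary points, up to an unspecified constant. Lawler and Viklund \cite{LV1,LV2} then proved convergence to SLE$_2$ parametrized by Minkowski content, again with an unspecified constant in the time scale. The Green's function of radial SLE was represented in \cite{AKL} as an expectation, which was not evaluated for $\kappa=2$. On the lattice, Kenyon and Wilson \cite{KW} gave an algorithm for computing $\Prob\{x\in\hat S\}$ for each fixed $x$.

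Our aim is to compute the constants. With $\zeta$ the Riemann zeta function, let
\[ c_*=2^{-23/8}\,\pi^2\,e^{9\zeta'(-1)}=0.30357\ldots \]
For bounded domains we also need a function. Let
\[ h(s)=\frac{\Gamma(s-\frac12)\Gamma(s+\frac12)\Gamma(s+\frac32)}{\Gamma(s)\Gamma(s+1)^2}, \]
\[ {\cal K}(w,y)=\frac1{\pi^3}\sum_{j\ge0}\sum_{k\ge1}k\,h(k)\,y^{k-1}\,\frac{\partial}{\partial s}\Big[\frac{h(s)w^s}{s+k}\Big]_{s=j}. \]
Since $h(0)=0$, this kernel is continuous on $[0,1)^2$. Let $\tau(t)$ be the Fredholm determinant $\det(I+{\cal K})$ on $L^2(0,t)$, and let
\[ \Phi(r)=\Big(\frac{1+r}{r(1-r)}\Big)^{3/4}\,\tau\Big(\frac{4r}{(1+r)^2}\Big),\qquad 0<r<1 . \]
Note that $\Phi(r)\sim r^{-3/4}$ as $r\to0$.

Finally, let $\D$ be the unit disk, and run radial SLE$_2$ in $b\D$, $b>1$, from a uniform boundary point to $0$. Let $Y_b$ be its Minkowski content in $\D$, and let $X_b$ be the content of the part after its last visit to $\partial\D$. We will see that $\theta=\lim_{b\to\infty}\E[X_b]/\E[Y_b]$ exists and lies in $(0,1]$.

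\begin{theorem}\label{main}
As $|x|\to\infty$,
\begin{equation}\label{m1}
\Prob\{x\in\hat S\}\sim c_*\,|x|^{-3/4}.
\end{equation}
Moreover,
\begin{align}
\lim_{n\to\infty} n^{-5/4}\,\E[\#(\hat S\cap C_n)]&=\frac{8\pi}5\,c_*=1.5259\ldots,\label{m2}\\
\lim_{n\to\infty} n^{-5/4}\,\E[M_n]&=2\pi c_*\int_0^1r\,\Phi(r)\,dr,\label{m3}\\
\lim_{n\to\infty} n^{-5/4}\,\E[\hat\sigma_n]&=\frac{8\pi}5\,c_*\,\theta.\label{m4}
\end{align}
\end{theorem}

The existence of these limits is largely a consequence of \cite{LV2}; the point of the theorem is their values. The first three are explicit. In (\ref{m4}) we determine the lattice-dependent factor, but we have not evaluated the universal ratio $\theta$. For comparison with (\ref{m1}), the exact values in \cite{KW} give $|x|^{3/4}\Prob\{x\in\hat S\}\approx0.287,\ 0.299,\ 0.301$ at $x=(1,1),(2,2),(2,3)$.

Theorem \ref{main} will follow from a one-point estimate. Call a proper subset $A$ of $\Z^2$ {\em admissible} if each point of $A^c$ is joined to infinity within $A^c$ by steps of length at most $\sqrt2$. For a domain $\Omega$, write $A_N\to\Omega$ if two conditions hold: for each compact $V\subset\Omega$ we have $NV\cap\Z^2\subset A_N$ for large $N$, and each point of $\partial\Omega$ is a limit of points of $N^{-1}A_N^c$.

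\begin{theorem}\label{green}
Let $\Omega\ne\C$ be a simply connected domain containing $0$, and let $f$ map it conformally onto $\D$ with $f(0)=0$. If $A_N$ is admissible, $A_N\to\Omega$, and $x_N/N\to z\in\Omega\setminus\{0\}$, then
\[ N^{3/4}\,p_{A_N}(x_N)\longrightarrow c_*\,|f'(z)|^{3/4}\,\Phi(|f(z)|). \]
\end{theorem}

In particular, $\Phi(|z|)$ is, up to normalization, the Green's function of radial SLE$_2$ in $\D$ with a uniform starting point.

The main step is an exact formula. The probability that $\hat S$ crosses the diagonal at $(n,n)$ is $\frac12\det D_n$, where for $0\le i,l<n$,
\begin{equation}\label{Dn}
D_n(i,l)=\delta_{il}-K(i,l)+K(i,-1),\qquad
K(i,l)=\frac1{\pi^2}\sum_{k\ge0}\frac1{(i+k+\frac12)(l+k+\frac12)} .
\end{equation}
The arguments in \cite{L14,BLV} attach a sign to paths that wind around a point. When the walk starts in the interior there is one more puncture, and we use $2\times2$ matrices instead. The use of $SL_2$ connections for spanning trees is due to Kenyon \cite{K11}; see also \cite{KW}. We choose a connection that becomes diagonal after averaging over reflections.

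Section \ref{detsec} proves the determinant formula, together with a version for a slit plane. Section \ref{hilbsec} studies the truncations of $I-K$, and Section \ref{diagsec} deduces the asymptotics on the diagonal. Section \ref{domsec} shows that the one-point function is stable under small changes of the domain. The last section combines these results with \cite{LV2}.

The letter $c$ denotes positive constants that may vary. We use freely the Harnack inequality, the Beurling estimate, standard Green's function estimates, the basic properties of loop erasure, and Wilson's algorithm. All of these can be found in \cite{LL}.

\section{A Determinant Formula}\label{detsec}

Define $u_k,\gamma_k$ by
\[ (1-z)^{-1/2}=\sum_{k\ge0}u_kz^k,\qquad -(1-z)^{1/2}=\sum_{k\ge0}\gamma_kz^k, \]
and $u_k=\gamma_k=0$ for $k<0$. Then $\gamma_0=-1$, $\gamma_k>0$ for $k\ge1$, and
\[ \gamma_0+\cdots+\gamma_k=-u_k,\qquad u_k\sim(\pi k)^{-1/2},\qquad \gamma_k\sim k^{-3/2}/(2\sqrt\pi). \]
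The beta integral and analytic continuation give, for every $i\in\Z$,
\begin{equation}\label{beta}
\sum_{k\ge0}\frac{u_k}{k+i+\frac12}=\pi u_i,\qquad \sum_{k\ge0}\frac{\gamma_k}{k+i-\frac12}=-\pi\gamma_i .
\end{equation}

Fix integers $1\le n<R\le\infty$ and $m\ge3n$. Let $x_k=(n-k,n-k)$ and $x=x_0$, and let $A$ be $C_m$ with the slit $\{x_k:k\ge R\}$ removed. Take all edges that meet $C_m$, and identify the vertices outside $A$ to one vertex $\partial$. This gives a graph on the sphere, symmetric about the diagonal. The LERW in $A$ is the path from $0$ to $\partial$ in its uniform spanning tree.

Let ${\cal F}$ be the set of faces, and $\Delta$ the Laplacian (degree minus adjacency) of the dual graph. The diagonal is a closed curve passing alternately through vertices and faces. Give the label $i$ to the face between $x_i$ and $x_{i+1}$. The set $Z$ of diagonal faces is the union of
\[ Z_0=\{i\ge n\},\qquad Z_1=\{0,\ldots,n-1\},\qquad Z_2=\{i<0\}. \]
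Let $H(y,\cdot)$ be the hitting distribution of $Z$ for the dual walk started at $y$. Let $\Lambda$ be the Schur complement of $\Delta$ on $Z$. It is again a Laplacian, so all its cofactors have a common value $\det'\Lambda$.

Let $\Lambda^\times$ be $\Lambda$ with the entries in $Z_1\times Z_2$ set to zero; the entries in $Z_2\times Z_1$ are kept. It describes the dual walk observed on $Z$ and killed when it jumps from $Z_1$ to $Z_2$. Hence it has a nonnegative inverse $G^\times$, and $G^\times(0,-1)>0$. Put
\[ q=\frac{\det\Lambda^\times}{2\det'\Lambda}\,G^\times(0,-1), \]
\[ f_1(y)=\sum_{j\notin Z_1}H(y,j)\frac{G^\times(0,j)}{G^\times(0,-1)},\qquad
f_2(y)=\sum_{j\notin Z_2}H(y,j)\frac{G^\times(j,-1)}{G^\times(0,-1)}. \]

\begin{proposition}\label{exact}
The LERW in $A$ crosses the diagonal at $x$ with probability $q$. If $w$ is one of the two nondiagonal faces at $x$, then
\[ p_A(x)=q\,[f_1(w)+f_2(w)]. \]
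\end{proposition}

{\bf Proof.} Call the two sides of the diagonal $+$ and $-$, with $w$ on the $+$ side. Let $E_{ab}$ be the $2\times2$ matrix units, and let $J_i$ equal $0$, $E_{12}$, $E_{21}$ for $i$ in $Z_0$, $Z_1$, $Z_2$ respectively. A dual step from $i\in Z$ into the side $\pm$ carries the matrix $I\pm J_i$, and the reverse step carries its inverse $I\mp J_i$. All other steps carry $I$. Let $W(\omega)\in SL_2$ be the ordered product along a dual path $\omega$.

The product around a primal vertex is $I$, except at $0$, $\partial$ and $x$, where its trace is $2$, $2$ and $-2$. Regard these three points as punctures. A simple closed curve has at most one puncture on one of its sides. So its matrix has trace $-2$ if it separates $x$ from both $0$ and $\partial$, and trace $2$ otherwise.

Let $y\ne y'$ be two of the four faces at $x$; these faces are the corners of a dual square. Let $W_1,W_2$ be the matrices of the two arcs of the square from $y'$ to $y$, and put
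\[ \ell(X)={\textstyle\frac14}\tr[X(W_1+W_2)]. \]
Call a self-avoiding dual path $\eta$ from $y$ to $y'$ {\em separating} if, when closed up through the inside of the square, it separates $0$ from $\partial$. We can close it on either side of $x$. If $\eta$ is separating, both resulting curves have trace $2$. If it is not, exactly one of them has trace $-2$. Therefore
\[ \ell(W(\eta))=1\{\eta\mbox{ is separating}\}. \]

Let $\Delta^W$ be the Laplacian with each adjacency replaced by the matrix of that step. For large $\lambda$ and $B\subset{\cal F}$, let $d(B)$ be the positive square root of the determinant of $\Delta^W+\lambda$ restricted to $B$. Expand $G^W=(\Delta^W+\lambda)^{-1}$ as a sum over walks, and group the walks by their loop erasures. Since $X+X^{-1}=(\tr X)I$ in $SL_2$, reversal shows that the sum over loops in $B$ based at $v$ is a scalar matrix. By Jacobi's formula for minors of an inverse, the scalar is $d(B\setminus\{v\})/d(B)$. These factors telescope, and
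\begin{equation}\label{sep}
d({\cal F})\,\ell(G^W(y,y'))=\sum_{\eta\ {\rm separating}}d({\cal F}\setminus\eta).
\end{equation}

A loop that avoids a separating $\eta$ lies in a disk whose only puncture is $0$ or $\partial$. Its matrix is thus conjugate to a power of a unipotent matrix, and has trace $2$. Expanding the logarithm of the determinant in loops, we get $d({\cal F}\setminus\eta)=\det(\Delta+\lambda)_{{\cal F}\setminus\eta}$. At $\lambda=0$ this is the number of dual spanning trees that contain $\eta$.

We now compute the left side of (\ref{sep}). An excursion from $i\in Z$ to $j\in Z$ and its reflection have average matrix
\[ \hf[(I+J_i)(I-J_j)+(I-J_i)(I+J_j)]=I-J_iJ_j . \]
This equals $E_{22}$ on $Z_1\times Z_2$, $E_{11}$ on $Z_2\times Z_1$, and $I$ otherwise. So the Schur complement of $\Delta^W+\lambda$ on $Z$ is $\Lambda^\times_\lambda\oplus(\Lambda^\times_\lambda)^T$, where $\Lambda^\times_\lambda$ is formed from $\Delta+\lambda$ as $\Lambda^\times$ was from $\Delta$. In particular,
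\[ d({\cal F})=\det(\Delta+\lambda)_{{\cal F}\setminus Z}\,\det\Lambda^\times_\lambda. \]
Both sides of (\ref{sep}) are now rational in $\lambda$, and we may set $\lambda=0$. The number of dual spanning trees is $\det\Delta_{{\cal F}\setminus Z}\det'\Lambda$. Hence the path from $y$ to $y'$ in the dual tree is separating with probability
\[ \frac{\det\Lambda^\times}{\det'\Lambda}\,\ell(G^W(y,y')). \]

For $(y,y')=(0,-1),\ (0,w),\ (w,-1)$, the functional $2\ell(X)$ is respectively $X_{11}$, $X_{11}-X_{12}$, $X_{11}+X_{21}$. For $i,j\in Z$ we have $G^W(i,j)={\rm diag}(G^\times(i,j),G^\times(j,i))$. Also
\[ G^W(0,w)=\sum_jH(w,j)\,G^W(0,j)(I+J_j), \]
\[ G^W(w,-1)=\sum_jH(w,j)\,(I-J_j)G^W(j,-1). \]
The three probabilities are therefore $q$, $qf_1(w)$ and $qf_2(w)$.

By planar duality, the first event says that the LERW crosses the diagonal at $x$. The other two say that it uses the edge between $y$ and $y'$. A path through $x$ uses two of the four edges at $x$, so reflection symmetry gives the formula for $p_A(x)$. \eop

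We need some facts from \cite[Sections 8, 15, 19]{Spi} about the walk on the whole square lattice, observed on a diagonal. The potential kernel at $(k,k)$ is $\frac4\pi\sum_{j=1}^{|k|}(2j-1)^{-1}$. The analogue of $\Lambda$ has symbol $2|1-e^{i\vartheta}|$, that is,
\begin{equation}\label{Lam}
\Lambda_\infty(i,j)=-\frac2\pi\Big[\frac1{i-j-\frac12}-\frac1{i-j+\frac12}\Big]=2\sum_{\rho\in\Z}\gamma_{\rho-i}\gamma_{\rho-j}.
\end{equation}
The Green's function of $\Lambda_\infty$ on the half line $\{k\ge R\}$ is
\begin{equation}\label{half}
\hf\sum_{\rho\ge R}u_{k-\rho}\,u_{k'-\rho}.
\end{equation}

The next lemma is of the same type as the local computations in \cite{KW2}.

\begin{lemma}\label{root2}
As $n\to\infty$, $p_A(x)/q\to\sqrt2$, uniformly in $R$ and $m$.
\end{lemma}

{\bf Proof.} The function $f_1$ is nonnegative, symmetric, zero on $Z_1$, and harmonic off $Z$, and $f_1(-1)=1$. It is also harmonic at each $j\in Z_2$, because $(G^\times\Lambda^\times)(0,j)=0$. Center the lattice at $x$. Along any sequence with $n\to\infty$, a subsequence converges pointwise to a symmetric $f\ge0$ that vanishes on the faces $i\ge0$ and is harmonic elsewhere.

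In each half plane, $f$ is the Poisson integral of its diagonal values plus a nonnegative multiple of the distance to the diagonal. Thus $\Lambda_\infty f$ is a nonnegative constant on $\{j<0\}$. The constant is zero, since $f$ dominates its Green potential and the rows of (\ref{half}) are not summable.

Since $u_{k+1}/u_k\to1$, the Martin kernel of (\ref{half}) has a single limit. It follows that $f(-1-k)=u_0+\cdots+u_k$. Summation by parts and (\ref{beta}) give $-\Lambda_\infty f(i)=2u_i$ for $i\ge0$.

Let $a_i\ge0$ be the value of $f$ at a face adjacent to both $i-1$ and $i$. The last identity reads $a_i+a_{i+1}=u_i$. Hence $a_i\to0$ and
\[ f(w)=a_0=\sum_{i\ge0}(-1)^iu_i=2^{-1/2}. \]
The same argument applies to $f_2$, with $Z_1$ and $Z_2$ exchanged. \eop

\begin{proposition}\label{detform}
As $m\to\infty$, $q$ tends to
\[ q_{n,R}=\hf\det\Big[D_n(i,l)+2\sum_{\rho\ge R}\gamma_{\rho-i}\sum_{j<0}\gamma_{\rho-j}\,U(j,l)\Big]_{0\le i,l<n}, \]
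where the sum over $\rho$ is absent if $R=\infty$, and
\[ U(j,l)=-\frac1{2\pi}\sum_{k=0}^{-1-j}\Big[\frac1{k+l+\frac12}-\frac1{k-\frac12}\Big]. \]
\end{proposition}

{\bf Proof.} By Cramer's rule, $2q$ is the ratio of the minors of $\Lambda^\times$ and $\Lambda$ obtained by deleting row $-1$ and column $0$. The inverse of this submatrix of $\Lambda$ is the matrix $U_m$ defined by $\Lambda U_m(\cdot,l)=\delta_l-\delta_{-1}$ and $U_m(0,l)=0$. Hence
\[ 2q=\det\Big[\delta_{il}-\sum_{j<0}\Lambda(i,j)\,U_m(j,l)\Big]_{0\le i,l<n}. \]

In the dual graph, the slit divides each diagonal face $i\ge R$ into two mirror images. By symmetry this does not change the voltages $U_m(j,l)$. So they converge to the voltages in the whole lattice, which equal $U(j,l)$ by the formula for the potential kernel. They are also bounded, uniformly in $j$ and $m$, by the graph distance from $l$ to $-1$.

The row $\Lambda(i,\cdot)$ is given by a hitting distribution, so it converges in $\ell^1$. Its limit is obtained from $\Lambda_\infty$ by allowing the walk to pass through $\{k\ge R\}$. By (\ref{Lam}), $\sum_k\Lambda_\infty(i,k)u_{k-\rho}=-2\gamma_{\rho-i}$. So by (\ref{half}) the limit is
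\[ \Lambda_\infty(i,j)-2\sum_{\rho\ge R}\gamma_{\rho-i}\gamma_{\rho-j}. \]
Finally, summation by parts gives $-\sum_{j<0}\Lambda_\infty(i,j)U(j,l)=-K(i,l)+K(i,-1)$. \eop

The limiting spanning tree of $\Z^2$ is connected \cite{Pem}, so for $R=\infty$ the tree path from $0$ to a fixed vertex is tight as $m\to\infty$. It follows that $q_{n,\infty}$ is the crossing probability for $\hat S$, and that for every $y\in\Z^2$,
\begin{equation}\label{inf}
p_{C_m}(y)\to\Prob\{y\in\hat S\}.
\end{equation}

\section{The Hilbert Matrix}\label{hilbsec}

Let $T_n=[\delta_{il}-K(i,l)]_{0\le i,l<n}$, and let
\[ \varphi(s)=\frac{\Gamma(\frac12+s)^2}{\Gamma(s)\Gamma(1+s)}. \]
Then $\varphi(s)\varphi(-s)=-\tan^2\pi s$, $\varphi(\frac12)=2/\pi$, $\varphi(1)=\pi/4$, and $\varphi\to1$ at infinity in $\Re s\ge-\frac14$. Let $\BG$ be the Barnes function, so that $\BG(1)=1$, $\BG(s+1)=\Gamma(s)\BG(s)$, and
\begin{equation}\label{barnes}
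\BG(\hf)^6=2^{1/4}\pi^{-3/2}e^{9\zeta'(-1)}.
\end{equation}
This section is devoted to the following result.

\begin{proposition}\label{hilb}
(a) The matrix $T_n^{-1}$ has nonnegative entries. The measures
\[ {\cal R}_n=\frac1n\sum_{i,l}T_n^{-1}(i,l)\,\delta_{((i+1)/n,\,(l+1)/n)} \]
converge weakly to a measure ${\cal R}$ on $(0,1]^2$, and for $\Re s,\Re t>0$,
\[ \int x^{s-\frac12}y^{t-\frac12}\,d{\cal R}_n\longrightarrow\int x^{s-\frac12}y^{t-\frac12}\,d{\cal R}=\frac1{\varphi(s)\varphi(t)(s+t)}. \]
In particular, $(xy)^{-\beta}$ is uniformly integrable for each $\beta<\frac12$.

(b) $\det T_n\sim\pi^2\,\BG(\frac12)^6\,n^{-1/4}$.
\end{proposition}

We use the continuous dual Hahn polynomials \cite[Section 9.3]{KLS}. Let $a=(a_1,a_2,a_3)$ have positive entries, or let $a=a^0=(0,\frac12,\frac12)$. Put
\[ c_a(s)=\frac{\Gamma(2s)}{\prod_i\Gamma(a_i+s)},\qquad \mu_a(d\xi)=\frac{d\xi}{2\pi|c_a(i\xi)|^2},\quad\xi>0. \]
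The monic orthogonal polynomials in $\xi^2$ have squared norms $k!\prod_{i<j}\Gamma(k+a_i+a_j)$. They are complete, since $\mu_a$ has exponential tails. If ${\cal H}_n(\mu)=\det[\int\xi^{2(i+j)}d\mu]_{0\le i,j<n}$, then
\begin{equation}\label{hankel}
{\cal H}_n(\mu_a)=\BG(n+1)\prod_{i<j}\frac{\BG(n+a_i+a_j)}{\BG(a_i+a_j)}.
\end{equation}

At $\xi^2=-s^2$, $s>0$, the $k$th monic polynomial is $(-1)^kk!\,(a_1+a_2)_k$ times the coefficient of $z^k$ in
\[ (1-z)^{-a_3-s}\,{}_2F_1(a_1-s,a_2-s;a_1+a_2;z). \]
Let $P_k^a$ be the orthonormal polynomial, with its sign chosen so that its value $P^a_k[s]$ at $\xi^2=-s^2$ is positive. Gauss's evaluation of ${}_2F_1$ at $z=1$ and singularity analysis give
\begin{equation}\label{Pas}
P_k^a[s]\sim c_a(s)\,k^{s-\frac12},\qquad k\to\infty.
\end{equation}

For $a=a^0$ we have $\mu_a(d\xi)=2\pi\sech(\pi\xi)\,d\xi$, and these polynomials diagonalize the Hilbert matrix \cite{KS}:
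\[ \int P_i^{a^0}P_l^{a^0}\sech(\pi\xi)\,d\mu_{a^0}=\frac1{\pi(i+l+\frac12)}. \]
(By the three-term recurrence, the Fourier transform of $\sqrt\pi P_k^{a^0}\sech\pi\xi$ is $\sech(t/2)\tanh^{2k}(t/2)$. Now apply Plancherel's theorem.) Since $K$ is the square of this matrix, $T_n$ is the Gram matrix of $P_0^{a^0},\ldots,P_{n-1}^{a^0}$ for the measure
\[ \nu=\tanh^2(\pi\xi)\,\mu_{a^0}=|\varphi(i\xi)|^2\mu_{a^0}. \]

Fix $a$, and let $F$ be continuous on $[0,\infty]$. Identify the $k$th basis vector of $\ell^2$ with $\sqrt n\,1_{(k/n,(k+1)/n]}$. The matrix $[\int P^a_iP^a_lF\,d\mu_a]$ then becomes an operator $F^{(n)}$ on $L^2(0,\infty)$, equal to zero on the orthogonal complement of these step functions. Let $F^{(\infty)}$ be the Mellin multiplier that multiplies $x^{-1/2+i\xi}$ by $F(|\xi|)$. Let $\Pi$ be the projection onto $L^2(0,1)$. In the variable $-\log x$, $\Pi F^{(\infty)}\Pi$ is the Wiener--Hopf operator with symbol $F$.

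\begin{lemma}\label{strong}
$F^{(n)}\to F^{(\infty)}$ strongly. If $F=(\xi^2+s^2)^{-1}$ with $s>0$, the commutators $[\Pi,F^{(n)}]$ have rank at most two and converge in Hilbert--Schmidt norm.
\end{lemma}

{\bf Proof.} Take $F=(\xi^2+s^2)^{-1}$, and write $P_k=P^a_k[s]$ and $Q_k=\int P_k^aF\,d\mu_a$. By orthogonality, the $(i,l)$ entry of the matrix is $P_iQ_l$ for $i\le l$. This gives the bound on the rank.

The recurrence gives $\beta_k(P_{k+1}Q_k-P_kQ_{k+1})=1$, where $\beta_k\sim k^2$ is the ratio of consecutive norms of the monic polynomials. So $Q_k/P_k$ decreases, and its limit is $0$ because $Q\in\ell^2$ and $P\notin\ell^2$. By (\ref{Pas}),
\[ Q_l=P_l\sum_{k\ge l}\frac1{\beta_kP_kP_{k+1}}\sim\frac{l^{-s-\frac12}}{2s\,c_a(s)}. \]
Thus for $x<y$ the kernel of $F^{(n)}$ converges to $x^{s-1/2}y^{-s-1/2}/(2s)$, which is the kernel of $F^{(\infty)}$.

It is dominated by a constant times the limit kernel with $\min(s,\frac12)$ in place of $s$. That kernel defines a bounded operator and is square integrable on $(0,1)\times(1,\infty)$. Dominated convergence gives both limits.

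The maps $F\mapsto F^{(n)}$ are contractive algebra homomorphisms, so the Stone--Weierstrass theorem gives strong convergence for all $F$. \eop

{\bf Proof of Proposition \ref{hilb}(a).} Since $T_n$ is positive definite, the truncation of $K$ has norm less than one. Its entries are positive, so $T_n^{-1}$ has nonnegative entries.

Let $k_n(s,t)$ be the reproducing kernel of the polynomials of degree less than $n$ in $L^2(\nu)$, evaluated at $-s^2$ and $-t^2$, where $s,t>0$. Then
\begin{equation}\label{kn}
k_n(s,t)=\sum_{i,l<n}P_i^{a^0}[s]\,T_n^{-1}(i,l)\,P_l^{a^0}[t].
\end{equation}

We can also compute $k_n$ in the basis with $a=(\frac13,\frac13,\frac13)$. We have $\nu=F\mu_a$, where
\[ F=|\chi(i\xi)|^2,\qquad \chi(s)=\frac{\Gamma(\frac12+s)^4}{\Gamma(1+s)\Gamma(\frac13+s)^3}. \]
Both $\chi$ and $1/\chi$ are bounded and analytic in $\Re s\ge0$, and tend to $1$ at infinity. In particular $F$ is bounded below, so the inverses of $\Pi F^{(n)}\Pi$ on the step functions converge strongly. By Wiener--Hopf factorization,
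\[ \big\langle x^{s-\frac12},(\Pi F^{(\infty)}\Pi)^{-1}x^{t-\frac12}\big\rangle=\frac1{\chi(s)\chi(t)(s+t)}. \]
By (\ref{Pas}), the vector $(n^{-s}P^a_i[s])_{i<n}$ converges to $c_a(s)x^{s-1/2}$ in $L^2(0,1)$. Since $c_a/\chi=c_{a^0}/\varphi$, we get
\begin{equation}\label{knas}
k_n(s,t)\sim\frac{c_{a^0}(s)\,c_{a^0}(t)}{\varphi(s)\varphi(t)(s+t)}\,n^{s+t}.
\end{equation}

Compare this with (\ref{kn}), using (\ref{Pas}) and positivity. The moments of ${\cal R}_n$ in the statement are bounded for all $s,t>0$. So the region near the axes contributes uniformly little to each of them, and they converge to the stated values. The moments determine the weak limit, and the formula extends to complex $s,t$ by analyticity. \eop

{\bf Proof of Proposition \ref{hilb}(b).} Now take $a=(\frac12,1,\frac32)$ and
\[ F=\Big|\frac{\Gamma(\frac12+i\xi)\Gamma(\frac32+i\xi)}{\Gamma(1+i\xi)^2}\Big|^2=\prod_{k\ge1}F_k,\qquad
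F_k=\frac{(\xi^2+k^2)^2}{(\xi^2+(k-\frac12)^2)(\xi^2+(k+\frac12)^2)}. \]
The reason for this choice is that $F\mu_a=(\xi^2+\frac14)^2\nu$, while $F^{-1}\mu_a=\mu_{(1,1,1)}$. We have
\[ \frac{{\cal H}_n(F\mu_a)\,{\cal H}_n(F^{-1}\mu_a)}{{\cal H}_n(\mu_a)^2}=\det\big[I-\Pi F^{(n)}(I-\Pi)(F^{-1})^{(n)}\Pi\big]. \]

Since $\|F_k^{\pm1}-1\|_\infty=O(k^{-2})$, the commutator of $\Pi$ with $(F_k^{\pm1})^{(n)}$ has norm $O(k^{-2})$, uniformly in $n$. Its rank is at most four. By Lemma \ref{strong} and the Leibniz rule, the commutators of $\Pi$ with $(F^{\pm1})^{(n)}$ converge in Hilbert--Schmidt norm. So the determinant converges to the one with $n=\infty$.

That limit is the determinant of the product of the Wiener--Hopf operators with symbols $F$ and $F^{-1}$. By Widom's form of the Kac--Akhiezer constant \cite[Chapter 10]{BS}, it equals $\exp\int_0^\infty u\,\kappa(u)^2du$, where $\kappa$ is the inverse Fourier transform of $\log F$. Here
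\[ \kappa(u)=\frac{e^{-u/2}(1-e^{-u/2})^2}{u(1-e^{-u})},\qquad u>0. \]
Expanding $(1-e^{-u})^{-2}$ and using Frullani's integral, we find that the limit is
\[ \prod_{j\ge1}\Big[\frac{(j+\frac12)^4(j+\frac32)^4}{j(j+1)^6(j+2)}\Big]^j=\BG(\thf)^4\,\BG({\textstyle\frac52})^4. \]

By Christoffel's formula, ${\cal H}_{n-1}((\xi^2+\frac14)^2\nu)=k_n(\frac12,\frac12)\,{\cal H}_n(\nu)$. By (\ref{knas}), $k_n(\frac12,\frac12)\sim\pi n/4$. Together with (\ref{hankel}) this gives
\[ \det T_n=\frac{{\cal H}_n(\nu)}{{\cal H}_n(\mu_{a^0})}\sim\frac4{\pi n}\,\BG(\hf)^2\BG(\thf)^2\BG({\textstyle\frac52})^2\,\frac{\BG(n)\BG(n+\frac32)^2}{\BG(n+1)^3}. \]
The last fraction is asymptotic to $n^{3/4}$. Since $\BG(\frac32)=\sqrt\pi\,\BG(\frac12)$ and $\BG(\frac52)=\frac\pi2\BG(\frac12)$, the result follows. \eop

\section{Asymptotics on the Diagonal}\label{diagsec}

In this section $|y|$ denotes the sum of the entries of a vector, or the total mass of a measure. Let $g_l=\gamma_{l+1}$, so that $g_{-1}=-1$ and $\sum_{l\ge0}g_l=1$. Applying (\ref{beta}) twice gives
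\[ \sum_{l\ge-1}K(i,l)\,g_l=g_i,\qquad i\ge0. \]
Define a nonnegative vector $e=(e_l)_{l\ge0}$ by $e_l=g_l$ for $l\ge n$ and
\[ (e_0,\ldots,e_{n-1})^T=T_n^{-1}\sum_{l\ge n}K(\cdot,l)\,g_l . \]
On $\{0,\ldots,n-1\}$ we then have $K(\cdot,-1)=-T_n(g-e)$. Hence
\begin{equation}\label{rank1}
D_n=T_n[I-(g-e){\bf 1}^T],\qquad \det D_n=|e|\det T_n .
\end{equation}

\begin{lemma}\label{emeas}
The measures $n^{1/2}\sum_le_l\,\delta_{(l+1)/n}$ converge weakly to a measure ${\cal E}$ on $(0,\infty)$. The moments of order $s-\frac12$, $0<\Re s<1$, converge as well, and
\[ \int x^{s-\frac12}\,d{\cal E}=\frac{\sqrt\pi}{8\,\varphi(s)(1-s)}. \]
\end{lemma}

{\bf Proof.} For $0\le i\le l$ we have $K(i,l)\le c(i+1)^{-1/4}(l+1)^{-3/4}$. Also $nK(i,l)\to\log(y/z)/(\pi^2(y-z))$ as $(i/n,l/n)\to(y,z)$. This limit kernel multiplies $z^{t-1/2}$ by $\sec^2\pi t$ for $|\Re t|<\frac12$. Therefore $2\sqrt\pi\,n^{3/2}\sum_{l\ge n}K(i,l)g_l$ is at most $c((i+1)/n)^{-1/4}$, and as $i/n\to y>0$ it tends to
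\[ \frac1{2\pi i}\int_{\Re t=1/4}\frac{y^{t-\frac12}\sec^2\pi t}{1+t}\,dt. \]
Proposition \ref{hilb}(a) now gives the convergence, with
\[ 2\sqrt\pi\int x^{s-\frac12}d{\cal E}=\frac1{1-s}+\frac1{2\pi i\,\varphi(s)}\int_{\Re t=1/4}\frac{\sec^2\pi t\;dt}{\varphi(t)(s+t)(1+t)}. \]
Write $\sec^2(\pi t)/\varphi(t)=1/\varphi(t)-\varphi(-t)$. The first term contributes zero, as we see by closing the contour to the right. For the second we close it to the left, and the residues at $-s$ and $-1$ give $(\varphi(1)-\varphi(s))/(1-s)$. So the right side is $\varphi(1)/(\varphi(s)(1-s))$. \eop

In particular $|{\cal E}|=\pi^{3/2}/8$. By (\ref{rank1}), Proposition \ref{hilb}(b) and (\ref{barnes}),
\begin{equation}\label{qinf}
q_{n,\infty}\sim\frac{\pi^{7/2}}{16}\,\BG(\hf)^6\,n^{-3/4}=2^{-7/8}c_*\,n^{-3/4}.
\end{equation}

\begin{proposition}\label{slit}
If $n\to\infty$ and $n/R\to t\in(0,1)$, then $q_{n,R}/q_{n,\infty}\to\tau(t)$.
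\end{proposition}

{\bf Proof.} By Proposition \ref{detform} and the identity $\det(I+XY)=\det(I+YX)$, the ratio equals $\det(I+{\cal K}_n)$ on $\{R,R+1,\ldots\}$, where
\[ {\cal K}_n(\rho,\rho')=2\sum_{j<0}\gamma_{\rho-j}\,(UD_n^{-1}v)(j),\qquad v_i=\gamma_{\rho'-i}. \]
Let $y=T_n^{-1}v\ge0$, extended by zero to $l\ge n$. By (\ref{rank1}),
\[ D_n^{-1}v=y+\frac{|y|}{|e|}(g-e), \]
and this vector has sum $|y|/|e|$. The definition of $U$ and (\ref{beta}) give
\begin{equation}\label{UD}
(UD_n^{-1}v)(j)=-\frac1{2\pi}\sum_{l\ge0}\Big(y_l-\frac{|y|}{|e|}e_l\Big)\sum_{k=0}^{-1-j}\frac1{k+l+\frac12}\;-\;\frac{|y|}{2|e|}\,u_{-1-j}.
\end{equation}

Write $\rho=nr$, $\rho'=nr'$ and $j=-nb$, and note that $r,r'$ stay bounded away from $1$. The inner sum in (\ref{UD}) is at most $c(|j|/(l+1))^{1/4}$. By Proposition \ref{hilb}(a) and Lemma \ref{emeas}, the absolute value of (\ref{UD}) is at most
\[ c\,n^{-1/2}(r')^{-3/2}(b^{1/4}+b^{-1/2}). \]
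Hence $n|{\cal K}_n(\rho,\rho')|\le c(r')^{-3/2}$. By Hadamard's inequality we may pass to the limit term by term in the Fredholm series. It remains to find the pointwise limit of $n{\cal K}_n$.

As $i/n\to x$,
\[ n^{3/2}v_i\to\frac{(r'-x)^{-3/2}}{2\sqrt\pi}=\sum_{k\ge1}V_kx^{k-1},\qquad V_k=\frac{\Gamma(k+\frac12)}{\pi\Gamma(k)}(r')^{-k-\frac12}. \]
So $n^{1/2}\sum_ly_l\,\delta_{(l+1)/n}$ converges to a measure $\alpha$ whose moments are given by Proposition \ref{hilb}(a). Let $\tilde\alpha=\alpha-|\alpha|{\cal E}/|{\cal E}|$. Then $n^{1/2}$ times (\ref{UD}) tends to
\[ \Psi(b)=-\frac1{2\pi}\int\log(1+b/x)\,\tilde\alpha(dx)-\frac{4|\alpha|}{\pi^2\sqrt b}. \]
For $|\Re s|<\frac12$, the moment ${\cal M}(s)=\int x^s\,d\tilde\alpha$ is
\begin{align*}
{\cal M}(s)&=\sum_{k\ge1}\frac{V_k}{\varphi(s+\frac12)\varphi(k-\frac12)}\Big[\frac1{s+k}-\frac1{k(1-2s)}\Big]\\
&=\frac{s\,\Gamma(s-\frac12)\Gamma(s+\frac32)}{\pi\,\Gamma(s+1)^2}\sum_{k\ge1}\frac{k\,h(k)\,(r')^{-k-\frac12}}{s+k}.
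\end{align*}
The first line shows that ${\cal M}$ has residue $4|\alpha|/\pi^2$ at $s=\frac12$. The Mellin transform of $\log(1+x)$ is $\pi/(s\sin\pi s)$ for $-1<\Re s<0$. Therefore
\[ \Psi(b)=\frac1{2\pi i}\int_{\Re s=-1/4}{\cal I}(s)\,ds+\mathop{\rm Res}_{s=1/2}{\cal I}(s),\qquad
{\cal I}(s)=-\frac{{\cal M}(s)\,b^{-s}}{2s\sin\pi s}. \]

By dominated convergence, $n{\cal K}_n\to\pi^{-1/2}\int_0^\infty(r+b)^{-3/2}\Psi(b)\,db$. This integration replaces $b^{-s}$ by $\frac2\pi\Gamma(1-s)\Gamma(s+\frac12)r^{-s-1/2}$. So it replaces ${\cal I}(s)$ by
\[ -\frac{h(s)\,r^{-s-\frac12}}{\pi\sin^2\pi s}\sum_{k\ge1}\frac{k\,h(k)\,(r')^{-k-\frac12}}{s+k}. \]
Since $r>1$ and $h(s)=O(|s|^{-1/2})$ at infinity, we can move the contour to $+\infty$. The pole at $\frac12$ cancels the added residue. The poles at $0,1,2,\ldots$ give
\[ \lim n{\cal K}_n=r^{-1/2}(r')^{-3/2}\,{\cal K}(1/r,1/r'). \]
The substitution $w=1/r$ turns the Fredholm series of this kernel on $(1/t,\infty)$ into that of ${\cal K}$ on $(0,t)$. \eop

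\section{Change of Domain}\label{domsec}

We will use three known estimates.
\begin{enumerate}
\item[(E1)] If $C_{bn}\subset A$ and $b\ge8$, then up to the first exit from $C_n$, the law of the LERW from $0$ in $A$ has density $1+O(1/\log b)$ with respect to that of $\hat S$. See \cite{Mas} or \cite[Proposition 3.3]{BM}.
\item[(E2)] Condition a walk from $0$ to hit one set before another, both sets lying outside $C_{8n}$. Up to the first exit from $C_n$, the law of its loop erasure is comparable to that of $\hat S$ \cite[Corollary 3.5]{BM}.
\item[(E3)] If $S$ and $\hat S$ are independent, $\Prob\{S[1,\sigma_{C_n}]\cap\hat S[0,\hat\sigma_n]=\emptyset\}\le cn^{-3/4}$. Indeed, by \cite{BM} this probability is comparable to $n^{-2}\E[M_n]$; see also \cite{L14,LV1}.
\end{enumerate}

We begin with the usual decomposition of the one-point function, as in \cite{Mas,BM,LV2}. Let $A$ be admissible, with Green's function $G_A$. For a self-avoiding path $\eta$ in $A$ from $x$ to $v$ with $|\eta|$ steps, put
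\[ w_A(\eta)=4^{-|\eta|}\det(G_A|_{\eta\times\eta}),\qquad \Es_A(\eta)=\Prob^x\{S[1,\sigma_A]\cap\eta=\emptyset\}. \]
The product $w_A(\eta)\Es_A(\eta)$ is the probability that the LERW from $v$ begins with the reversal of $\eta$. These products sum to $p_A(v,x)$. Also, $w_A/G_A(x,v)$ is the law of the loop erasure of a walk from $x$ conditioned to hit $v$ before leaving $A$. We write $\E^*$ for expectation under this law.

Let $d=\dist(x,A^c)$ and $1\le r\le\min(|x-v|,d)/8$. Let $B(x,r)=x+C_r$, and let $\eta'$ be $\eta$ stopped on leaving $B(x,r)$. Let $\Es(\eta')$ be the probability that a walk from $x$ leaves this ball without returning to $\eta'$.

By admissibility, $G_A(x,v)\le c\log(d/r)$. A walk started within distance $O(r)$ of $x$ leaves $A$ before hitting $\eta'$ with probability $O(1/\log(d/r))$. So for any set ${\cal B}$ of paths,
\begin{equation}\label{key}
\sum_{\eta\in{\cal B}}w_A(\eta)\Es_A(\eta)\le c\,\E^*[\Es(\eta');\eta\in{\cal B}].
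\end{equation}
By (E2) and (E3), $\E^*[\Es(\eta')]\le cr^{-3/4}$. In particular,
\begin{equation}\label{upper}
p_A(v,x)\le c\,\min\{|x-v|,\dist(x,A^c)\}^{-3/4}.
\end{equation}

\begin{proposition}\label{stable}
Let $\Omega\ni0$ be a simply connected domain, possibly $\C$, and let $z\in\Omega\setminus\{0\}$. Suppose that the admissible sets $A_N$ and $A_N'$ both tend to $\Omega$, and that $x_N/N$ and $x_N'/N$ both tend to $z$. Then
\[ p_{A_N}(x_N)-p_{A_N'}(x_N')=o(N^{-3/4}). \]
\end{proposition}

{\bf Proof.} We drop the subscript $N$, and allow constants to depend on $\Omega$ and $z$. After translating $A'$, we have to compare $p_A(0,x)$ with $p_{A'}(v,x)$, where $|v|=o(N)$. Fix a closed Jordan domain $V_0\subset\Omega$ with $0$ and $z$ in its interior. Take $r=\delta_0N$, where the disk of radius $10\delta_0$ about $z$ lies in $V_0\setminus\{0\}$.

We first move the starting point. Run Wilson's algorithm in $A'$ from $v$ and then from $0$, and let $\delta>0$ be small. Suppose $x$ is on the branch from $v$ but not on the branch from $0$. Then either the walk from $0$ leaves $B(v,\delta N)$ before hitting the first branch, or the first branch visits $B(v,\delta N)$ after $x$.

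By the Beurling estimate and (\ref{upper}), the first case has probability $o(N^{-3/4})$. In the second case, the walk in the definition of $\Es_{A'}(\eta)$ visits $B(v,\delta N)$ and then leaves $B(v,r)$ without hitting $\eta$. Since $v\in\eta$, this gains a factor $c\delta^{1/2}$ in (\ref{key}). Letting $\delta\to0$, and then exchanging the roles of $0$ and $v$, we get
\[ p_{A'}(v,x)=p_{A'}(0,x)+o(N^{-3/4}). \]
From now on $v=0$.

Next we discard the paths $\eta$ that leave $NV$, where $V\subset\Omega$ is a large compact set. Given $\eta'$, the rest of $\eta$ is the loop erasure of a walk conditioned to hit $0$ before $\eta'\cup A^c$. Let $F(y)$ be the probability of that event starting from $y$. Let $\epsilon(V)$ be the largest probability that a walk from $NV_0$ leaves $NV$ and then returns to $NV_0$, all before hitting $\eta'\cup A^c$.

Let $y$ be the point at which the conditioned walk leaves $B(x,2r)$. It then leaves $NV$ with probability at most
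\[ \epsilon(V)\max_{\partial(NV_0)}F/F(y)\le c\,\epsilon(V), \]
by the Harnack inequality. Moreover $\limsup_N\epsilon(V)\to0$ as $V\uparrow\Omega$, uniformly in $\eta'$. For $\Omega=\C$ this holds because $\eta'$ has diameter at least $\delta_0N$. For $\Omega\ne\C$ it follows from the invariance principle and the Beurling estimate for $A^c$.

By (\ref{key}), the discarded paths contribute an arbitrarily small multiple of $N^{-3/4}$ when $V$ is large. The same holds for $A'$.

It remains to compare the weights of the paths $\eta\subset NV$, for fixed $V$. If $\Omega=\C$, their ratio tends uniformly to $1$ by (E1). Suppose $\Omega\neq\C$. By comparing both sets with $A\cap A'$, we may assume $A\subset A'$. Let $\epsilon_N$ be the largest probability that a walk from $NV$ leaves $A$ and then returns to $NV$ before leaving $A'$. The invariance principle and the Beurling estimate give $\epsilon_N\to0$. We have
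\[ 0\le\Es_A(\eta)-\Es_{A'}(\eta)\le\epsilon_N\,\Es(\eta'). \]
Since $G_A(x,0)$ is bounded, this difference contributes $o(N^{-3/4})$.

Finally, let $Q(y,y')$ be the probability that a walk from $y$ leaves $A$ and afterwards first hits $\eta$ at $y'$, before leaving $A'$. On $\eta\times\eta$ we have $G_{A'}=G_A+QG_{A'}$, and so
\[ w_A(\eta)/w_{A'}(\eta)=\det(I-Q). \]
The function $Q(\cdot,y')$ is harmonic in $A$, so $Q(y,y')\le c_VQ(0,y')$ for $y\in NV$. Hence $0\le\tr Q^k\le(c_V\epsilon_N)^k$, and $\det(I-Q)\to1$ uniformly in $\eta$. \eop

\section{The Growth Constants}

Let $D\ni0$ be a bounded simply connected domain with analytic boundary. Let $A_N(D)$ be the set of centers of the squares in the largest simply connected union of unit lattice squares that contains $0$ and has closure in $ND$. Theorem 1.1 of \cite{LV2} states the following, for some absolute constant $c_0>0$. Condition the LERW from $0$ in $A_N(D)$ to exit at $a_N$, where $a_N/N\to a\in\partial D$. Reverse it, and scale space by $N^{-1}$ and time by $(c_0N^{5/4})^{-1}$. Then it converges in law, as a parametrized curve, to radial SLE$_2$ from $a$ to $0$ parametrized by Minkowski content.

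Averaging over the exit point gives the same statement for the unconditioned walk, with $a$ chosen from harmonic measure. By \cite[Theorem 1.1]{BM}, the number of steps divided by $N^{5/4}$ has a bounded exponential moment, so it is uniformly integrable.

\medskip
{\bf Proof of Theorem \ref{green}.} By the above, the measures $N^{-5/4}\sum_xp_{A_N(D)}(x)\,\delta_{x/N}$ converge to $c_0$ times the expected content measure of the SLE curve. By (\ref{upper}) and Proposition \ref{stable}, the functions $N^{3/4}p_{A_N(D)}(N\,\cdot)$ are locally bounded and asymptotically equicontinuous on $D\setminus\{0\}$. Hence they converge locally uniformly to a continuous density $g_D$ of the limit measure.

Radial SLE and harmonic measure are conformally invariant, and the content is conformally covariant with exponent $5/4$ \cite{LR}. So there is a continuous function $g$ on $(0,1)$ such that
\[ g_D(z)=|f_D'(z)|^{3/4}\,g(|f_D(z)|) \]
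whenever $f_D$ maps $D$ conformally onto $\D$ and fixes $0$.

For general $\Omega$, let $\Omega_k=f^{-1}((1-\frac1k)\D)$. If $k=k(N)\to\infty$ slowly enough, then $A_N(\Omega_k)\to\Omega$ and $N^{3/4}p_{A_N(\Omega_k)}(x_N)-g_{\Omega_k}(z)\to0$. Proposition \ref{stable} now gives the theorem with $g$ in place of $c_*\Phi$.

To identify $g$, fix $r\in(0,1)$ and let $t=4r/(1+r)^2$. Take $N=n$, $x_N=(n,n)$ and $R=\lceil n/t\rceil$, and let $A_N$ be the complement of the slit of Section \ref{detsec}. Then $z=1+i$, and $\Omega$ is the image of $\D$ under
\[ f^{-1}(w)=(1+i)\,\frac{(1-r)^2}{r}\,\frac{w}{(1-w)^2}. \]
Thus $f(z)=r$ and $|f'(z)|=r(1-r)/(\sqrt2\,(1+r))$. The walk hits the slit almost surely, so $p_{A_N\cap C_m}(x_N)\to p_{A_N}(x_N)$ as $m\to\infty$. Lemma \ref{root2}, Propositions \ref{detform} and \ref{slit}, and (\ref{qinf}) give
\[ n^{3/4}p_{A_N}(x_N)\longrightarrow\sqrt2\cdot2^{-7/8}c_*\,\tau(t)=2^{-3/8}c_*\,\tau(t). \]
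Therefore $g(r)=c_*\Phi(r)$. \eop

{\bf Proof of Theorem \ref{main}.} Let $x_N/N\to z\ne0$. By Theorem \ref{green}, for large fixed $k$,
\[ N^{3/4}p_{C_{kN}}(x_N)\to c_*k^{-3/4}\Phi(|z|/k). \]
The right side tends to $c_*|z|^{-3/4}$ as $k\to\infty$. Apply Proposition \ref{stable} with $\Omega=\C$ to the sets $C_{k(N)N}$ and $C_{m(N)}$, where $k(N)\to\infty$ slowly and $m(N)/N\to\infty$. By (\ref{inf}) we can choose $m(N)$ so large that $p_{C_{m(N)}}(x_N)$ is within $1/N$ of $\Prob\{x_N\in\hat S\}$. This proves (\ref{m1}), and summing over $C_n$ gives (\ref{m2}).

Since $\E[M_n]=\sum_{x\in C_n}p_{C_n}(x)$, (\ref{m3}) follows from Theorem \ref{green}, (\ref{upper}) and dominated convergence.

For (\ref{m4}), let $\hat\sigma_{n,b}$ be the exit time from $C_n$ of the LERW in $A_n(b\D)$. The exit time of a curve from a disk about $0$ is monotone in the radius. By scaling, for all but countably many $b$ the exit time from $\D$ is therefore almost surely continuous at the reversed SLE curve in $b\D$. For such $b$,
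\[ n^{-5/4}\E[\hat\sigma_{n,b}]\to c_0\E[X_b]\in(0,\infty). \]
By (E1), $\E[\hat\sigma_{n,b}]=(1+O(1/\log b))\,\E[\hat\sigma_n]$. So $n^{-5/4}\E[\hat\sigma_n]$ has a positive finite limit, equal to $\lim_{b\to\infty}c_0\E[X_b]$. The exceptional values of $b$ can be included in this limit, because $b^{-5/4}\E[X_b]$ is monotone.

On the other hand, the limit measure has no mass at $0$ by (\ref{upper}), so
\[ c_0\E[Y_b]=c_*\int_\D b^{-3/4}\,\Phi(|z|/b)\,d^2z\longrightarrow\frac{8\pi}5\,c_*. \]
Since $X_b\le Y_b$, the limit $\theta$ exists in $(0,1]$, and (\ref{m4}) holds. \eop

\begin{thebibliography}{99}
\bibitem{AKL} T. Alberts, M. Kozdron and G. Lawler, The Green's function for the radial Schramm--Loewner evolution, J. Phys. A 45 (2012).
\bibitem{BM} M. Barlow and R. Masson, Exponential tail bounds for loop-erased random walk in two dimensions, Ann. Probab. 38 (2010).
\bibitem{BLV} C. Bene\v s, G. Lawler and F. Viklund, Scaling limit of the loop-erased random walk Green's function, Probab. Theory Related Fields 166 (2016).
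\bibitem{BS} A. B\"ottcher and B. Silbermann, {\em Analysis of Toeplitz Operators}, 2nd ed., Springer, 2006.
\bibitem{KS} T. Kalvoda and P. \v S\v tov\'\i\v cek, A family of explicitly diagonalizable weighted Hankel matrices generalizing the Hilbert matrix, Linear Multilinear Algebra 64 (2016).
\bibitem{K00} R. Kenyon, The asymptotic determinant of the discrete Laplacian, Acta Math. 185 (2000).
\bibitem{K11} R. Kenyon, Spanning forests and the vector bundle Laplacian, Ann. Probab. 39 (2011).
\bibitem{KW} R. Kenyon and D. Wilson, Spanning trees of graphs on surfaces and the intensity of loop-erased random walk on planar graphs, J. Amer. Math. Soc. 28 (2015).
\bibitem{KW2} R. Kenyon and D. Wilson, The Green's function on the double cover of the grid and application to the uniform spanning tree trunk, Ann. Inst. H. Poincar\'e Probab. Statist. 56 (2020).
\bibitem{KLS} R. Koekoek, P. Lesky and R. Swarttouw, {\em Hypergeometric Orthogonal Polynomials and Their $q$-Analogues}, Springer, 2010.
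\bibitem{L99} G. Lawler, A lower bound on the growth exponent for loop-erased random walk in two dimensions, ESAIM Probab. Statist. 3 (1999).
\bibitem{L14} G. Lawler, The probability that planar loop-erased random walk uses a given edge, Electron. Commun. Probab. 19 (2014).
\bibitem{LL} G. Lawler and V. Limic, {\em Random Walk: A Modern Introduction}, Cambridge University Press, 2010.
\bibitem{LR} G. Lawler and M. Rezaei, Minkowski content and natural parameterization for the Schramm--Loewner evolution, Ann. Probab. 43 (2015).
\bibitem{LV1} G. Lawler and F. Viklund, Convergence of loop-erased random walk in the natural parameterization, Duke Math. J. 170 (2021).
\bibitem{LV2} G. Lawler and F. Viklund, Convergence of radial loop-erased random walk in the natural parametrization, arXiv:1703.03729.
\bibitem{Mas} R. Masson, The growth exponent for planar loop-erased random walk, Electron. J. Probab. 14 (2009).
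\bibitem{Pem} R. Pemantle, Choosing a spanning tree for the integer lattice uniformly, Ann. Probab. 19 (1991).
\bibitem{Spi} F. Spitzer, {\em Principles of Random Walk}, 2nd ed., Springer, 1976.
\end{thebibliography}

\end{document}
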